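\documentclass{article}
\usepackage[english]{babel}
\usepackage{hyperref,amsmath,amsfonts,amssymb,amsthm}

\title{The Lifetime of the Hartree Approximation for an Unstable Fermi Sea with Coulomb Interaction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\allowdisplaybreaks[1]

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\RRR}{\mathbb{R}}
\newcommand{\ZZZ}{\mathbb{Z}}
\newcommand{\TTT}{\mathbb{T}}
\newcommand{\EEE}{\mathbb{E}}
\newcommand{\tr}{\mathrm{tr}}
\renewcommand{\Re}{\mathrm{Re}\,}
\renewcommand{\Im}{\mathrm{Im}\,}
\newcommand{\sfa}{\mathsf{a}}
\newcommand{\sfb}{\mathsf{b}}
\newcommand{\sfc}{\mathsf{c}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
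\newcommand{\cV}{\mathcal{V}}
\newcommand{\step}[1]{\medskip\noindent\textbf{#1}}

\newcounter{remarks}
\begin{document}

\maketitle

\begin{abstract}
We study $N$ fermions on the three-dimensional torus with repulsive or attractive Coulomb interaction, without cutoff, in the semiclassical mean-field scaling. The initial state is a Slater determinant of plane waves whose velocity profile is linearly unstable with growth rate $\lambda$. The Hartree and Hartree-Fock equations predict that this state never moves. Under a generic simplicity condition we prove two results. First, the prediction is correct up to the time $\frac{2}{3\lambda}\log N+O(1)$, and at this time no Slater determinant approximates the wave function any longer. Second, we determine the dynamics through the breakdown: the state converges to a mixture of nonlinear solutions of the Vlasov-Poisson equation, with an explicit Gaussian law that comes from the zero-point fluctuations of the Fermi surface.
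\end{abstract}

\noindent\textbf{MSC class:} 35Q40, 35Q83, 81V70, 82C10

\section{Introduction}

A system of $N$ spinless fermions on the torus $\TTT^3=(\RRR/2\pi\ZZZ)^3$ has an antisymmetric wave function $\psi^t\in L^2(\TTT^{3N})$. We normalize the measure $dx$ on $\TTT^3$ to total mass one. In the semiclassical mean-field scaling, $\hbar$ is of order $N^{-1/3}$ and the Schr\"odinger equation reads
\begin{equation}\label{Schr}
i\hbar\partial_t\psi^t=H\psi^t,\qquad H=H_0+W=-\frac{\hbar^2}{2}\sum_{i=1}^N\Delta_i+\hbar^3\sum_{i<j}V(x_i-x_j).
\end{equation}
We take for $V$ the periodic Coulomb potential,
\begin{equation}
V(x)=\sum_{k\in\ZZZ^3\setminus\{0\}}\hat V(k)e^{ik\cdot x},\qquad \hat V(k)=g|k|^{-2}.
\end{equation}
The case $g>0$ describes electrons in a neutralizing background, and $g<0$ describes gravitating particles.

Hartree and Hartree-Fock theory replace $\psi^t$ by a Slater determinant $\bigwedge\phi_j^t$ whose orbitals move in a self-consistent field. The error is usually measured by the trace norm distance of the one-particle density matrices $\gamma_\psi=\tr_{2,\ldots,N}|\psi\rangle\langle\psi|$. For Coulomb interaction, Petrat \cite{petrat} bounded this error on times that are of order $N^{-1/3}$ in the units of \eqref{Schr}. On such times the motion is free to leading order, and he asked whether the approximation extends to times of order one. Behind this question is a more basic one. \emph{How long does mean-field theory last, and what describes the system when it ends?} We answer both parts for unstable Fermi seas.

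Given a region $\Omega\subset\RRR^3$ of velocities, the Fermi sea is the state
\begin{equation}\label{sea}
\psi^0=\bigwedge_{p\in\Lambda}e^{ip\cdot x},\qquad \Lambda=\{p\in\ZZZ^3:\hbar p\in\Omega\},\qquad N=\#\Lambda\approx|\Omega|\hbar^{-3}.
\end{equation}
By translation invariance it is an exact stationary solution of both the Hartree and the Hartree-Fock equations. Its classical counterpart is the stationary solution $f=1_\Omega(v)$ of the Vlasov-Poisson equation
\begin{equation}\label{VP}
\partial_\tau f+v\cdot\nabla_xf+E_f\cdot\nabla_vf=0,\qquad E_f=-\nabla V*\rho_f,\qquad\rho_f=\int f\,dv.
\end{equation}
This solution can be unstable. The standard examples are two counter-streaming Fermi balls of electrons and a single gravitating Fermi ball.

Mean-field theory contains nothing that would trigger the instability, but the wave function does. On a heuristic level, a density wave with wave vector $q$ can only move those particles for which $p\in\Lambda$ and $p+q\notin\Lambda$. There are about $\hbar^{-2}$ of them, so the relative quantum fluctuation of the wave is
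\begin{equation}\label{seed}
\hbar^3\sqrt{\hbar^{-2}}=\hbar^2\sim N^{-2/3}.
\end{equation}
Because of the Pauli principle, this is much smaller than the fluctuation $N^{-1/2}$ of independent particles. If the wave grows like $e^{\lambda t}$, it becomes macroscopic at the time
\begin{equation}\label{T}
T=\frac{2}{\lambda}\log\frac1\hbar=\frac{2}{3\lambda}\log N+O(1).
\end{equation}
Theorem~\ref{thm:1} states that $T$ is the lifetime of the mean-field approximation, up to $O(1)$. Theorem~\ref{thm:2} identifies the limit of $\psi^{T+\tau}$ for every $\tau\in\RRR$, including the fully nonlinear stage. The limit is a random solution of \eqref{VP} which leaves $1_\Omega$ at $\tau=-\infty$ with a Gaussian amplitude.

There are two main difficulties. The first is the Coulomb singularity. The nonlinear terms in the equation for a density wave must be shown to be smaller than the seed \eqref{seed}. We bound them by an operator $K$ that counts excitations, weighted by their distance from the Fermi surface. Direct estimates leave an error of the same order $\hbar^2$ as the seed, caused by momentum transfers of order $1/\hbar$. We gain a power of $\hbar$ by averaging over the fast oscillations of these terms. The second difficulty is that a Gronwall estimate with any rate larger than the true one is useless at time $T$. We obtain the exact rate from an operator inequality for a combination of $K$ and the linearized modes. Its resolvent takes over the role that a stopping time would play for a classical system.

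We end this section with a survey of related work. The Vlasov equation was derived from fermionic dynamics with regular interactions by Narnhofer and Sewell \cite{NS} and Spohn \cite{spohn}. For regular interactions, the Hartree-Fock equations were derived in \cite{EESY,BPS,PP}. The bounds of \cite{BPS} grow doubly exponentially and so reach times of order $\log\log N$. For Coulomb interaction there are the results \cite{BBPPT,petrat} in other scalings and the result \cite{PRSS} on bounded times, which assumes commutator bounds on the Hartree-Fock solution. These bounds hold for translation invariant states. Mixed states with potentials $|x|^{-a}$, $a<1/2$, are treated in \cite{CLS}. Fluctuations around the stable Fermi ball have been studied by bosonization, see \cite{BNPSS} for the dynamics and \cite{HPR,CHN} for the energy. Bounding pair operators by the excitation energy is an idea from \cite{HPR}, and we use an anticommutator argument that goes back to Bell, see \cite{christiansen}. The use of a bounded function of a counting operator follows Pickl \cite{pickl}.

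For classical particles, \eqref{VP} has recently been derived without cutoff in two dimensions \cite{DJ} and, for short times, in three dimensions \cite{HL}. Han-Kwan and Nguyen \cite{HKN} constructed classical configurations that leave an unstable equilibrium in times of order $\log N$. Our treatment of the instability builds on the bootstrap argument of Guo and Strauss \cite{GS}, and the passage from hierarchies to measures on solutions is as in \cite{ALR}. That quantum fluctuations act as random initial data for mean-field dynamics is the premise of the stochastic mean-field method of nuclear physics \cite{ayik}. Rigorous results on the amplification of noise to macroscopic size exist for stochastic spin systems \cite{DOPT}. We know of no earlier result that locates the breakdown of mean-field theory for \eqref{Schr} or describes the state beyond it, even for smooth interactions.

\section{Main Results}

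Throughout, $\Omega$ is a finite union of disjoint compact convex bodies whose boundaries are smooth and have positive Gaussian curvature. We denote by $\psi^t$ the solution of \eqref{Schr} with initial condition \eqref{sea}. The dielectric function of $\Omega$ is
\begin{equation}
\varepsilon_q(z)=1+g\int_\Omega\frac{dv}{(z-iq\cdot v)^2},\qquad q\in\ZZZ^3\setminus\{0\},\quad\Re z>0.
\end{equation}
We have $|\varepsilon_q(z)-1|\le C(|q|\Re z)^{-1}$, and $\varepsilon_q(z)\to1$ as $|z|\to\infty$. Hence, for each $a>0$, there are only finitely many pairs $(q,z)$ with $\varepsilon_q(z)=0$ and $\Re z\ge a$. We make the following assumption.

\medskip
\noindent\textbf{(U)} \emph{Some $\varepsilon_q$ has a zero with positive real part. If $\lambda$ denotes the largest real part of all such zeros, then all zeros with $\Re z=\lambda$ are simple.}
\medskip

\begin{theorem}\label{thm:1}
Assume \textup{(U)} and define $T$ by \eqref{T}. There are $C,c>0$ such that for all small $\hbar$ and all $t\ge0$,
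\begin{equation}\label{upper}
\big\|\gamma_{\psi^t}-\gamma_{\psi^0}\big\|_\tr\le C\big(N^{-2/3}e^{\lambda t}\big)^c.
\end{equation}
On the other hand, for every $\tau\in\RRR$,
\begin{equation}\label{lower}
\liminf_{\hbar\to0}\ \inf_{\phi_1,\ldots,\phi_N}\big\|\gamma_{\psi^{T+\tau}}-\gamma_{\wedge\phi_j}\big\|_\tr>0,
\end{equation}
where the infimum is over all orthonormal families in $L^2(\TTT^3)$.
\end{theorem}

\noindent\textbf{Remarks.}
\begin{enumerate}
\setcounter{enumi}{\theremarks}
\item Thus the Hartree and Hartree-Fock approximations are valid when $T-t\to\infty$. At $t=T+O(1)$ they fail, and so does every other theory based on a single Slater determinant.

\item Let $\Omega$ be the unit ball. An integration by parts gives
\[
\varepsilon_q(z)=1+2\pi g\int_{-1}^1\frac{u^2\,du}{z^2+|q|^2u^2}.
\]
All zeros are real and simple, and (U) holds exactly when $g<-1/(4\pi)$. This is the Jeans instability.

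\item Let $\Omega$ consist of two unit balls centered at $\pm(u,0,0)$, with $u>1$. For $q=(1,0,0)$, the function $\varepsilon_q$ is real on $(0,\infty)$, and it changes sign if $g\int_\Omega v_1^{-2}dv>1$. This is the two-stream instability. For any $\Omega$, the zeros of $\varepsilon_q'$ do not depend on $g$. Therefore the simplicity condition fails for at most countably many $g$.

\item If no $\varepsilon_q$ has a zero with $\Re z>0$, our proof gives \eqref{upper} for every $\lambda>0$. The approximation then lasts longer than any multiple of $\log N$.
\setcounter{remarks}{\value{enumi}}
\end{enumerate}

We now describe the state at times $T+\tau$. Let $(q_j,z_j)$, $j=1,\ldots,J$, be the pairs with $\varepsilon_{q_j}(z_j)=0$ and $\Re z_j=\lambda$, and put
\begin{equation}
\varphi_j(v)=(z_j-iq_j\cdot v)^{-1}.
\end{equation}
For each $j$ there is an index $\bar\jmath$ with $(q_{\bar\jmath},z_{\bar\jmath})=(-q_j,\overline{z_j})$. We call $\zeta\in\mathbb C^J$ \emph{admissible} if $\zeta_{\bar\jmath}=\overline{\zeta_j}$ for all $j$. Let $a_p^*$ and $a_p$ create and annihilate the plane wave $e^{ip\cdot x}$. We use the classical and quantum observables
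\begin{equation}
f_q(\varphi)=\iint f(x,v)e^{iq\cdot x}\varphi(v)\,dx\,dv,\qquad F_q(\varphi)=\hbar^3\sum_{p\in\ZZZ^3}\varphi\big(\hbar p+\tfrac{\hbar q}2\big)a^*_{p+q}a_p.
\end{equation}
Thus $F_q(\varphi)$ is $\hbar^3$ times the sum over all particles of the Weyl quantization of $e^{iq\cdot x}\varphi(v)$. By a \emph{weak solution} of \eqref{VP} we mean a weak-$*$ continuous distributional solution with $0\le f\le1$ and $\iint f=|\Omega|$, for which $\iint|v|^2f$ is locally integrable in time.

\begin{proposition}\label{prop}
Assume \textup{(U)}. For each admissible $\zeta$ there is exactly one weak solution $f=f^\zeta$ of \eqref{VP} on $\RRR$ such that, as $\tau\to-\infty$,
\begin{equation}\label{asympt}
\|f(\tau)-1_\Omega\|_1=O(e^{\lambda\tau}),\qquad e^{-z_j\tau}f(\tau)_{q_j}(\varphi_j)\to\zeta_j\quad\text{for all }j.
\end{equation}
For each $\tau$, the map $\zeta\mapsto f^\zeta(\tau)$ is injective.
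\end{proposition}

\begin{theorem}\label{thm:2}
Assume \textup{(U)}, and let $\hbar\to0$ along a sequence for which the limits $\omega_j=\lim e^{iT\Im z_j}$ exist. Let $\zeta$ be the admissible centered Gaussian vector with
\begin{equation}\label{cov}
\EEE\,\zeta_i\overline{\zeta_j}=\frac12\,\delta_{q_i,q_j}\,\omega_i\overline{\omega_j}\int_{\partial\Omega}|q_j\cdot\mathbf n|\,\varphi_i\overline{\varphi_j}\,dS,
\end{equation}
where $\mathbf n$ is the outer normal. Then, for all $\tau\in\RRR$, $m\ge1$, $k_1,\ldots,k_m\in\ZZZ^3$ and $\phi_1,\ldots,\phi_m\in C_c^\infty(\RRR^3)$,
\begin{equation}\label{mixture}
\lim_{\hbar\to0}\Big\langle\psi^{T+\tau},F_{k_1}(\phi_1)\cdots F_{k_m}(\phi_m)\psi^{T+\tau}\Big\rangle=\EEE\prod_{i=1}^mf^\zeta(\tau)_{k_i}(\phi_i).
\end{equation}
\end{theorem}

\noindent\textbf{Remarks.}
\begin{enumerate}
\setcounter{enumi}{\theremarks}
\item Equivalently, the suitably normalized $m$-particle Wigner functions converge weakly to $\EEE\,f^\zeta(\tau)^{\otimes m}$. The state $\psi^t$ is pure and the dynamics has no noise, so the randomness is entirely of quantum origin.

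\item The limits $\omega_j$ always exist along subsequences. If the $z_j$ are real or the $q_j$ are distinct, they drop out of \eqref{cov} and no subsequence is needed.

\item There is no restriction on $\tau$. In particular, the theorem continues to hold if the Fermi surface folds and the density loses regularity.

\item The exponent $c$ in \eqref{upper} is not optimized, and we obtain no rate in \eqref{mixture}. The proof uses the translation invariance of $\psi^0$, and we do not treat trapped gases.
\setcounter{remarks}{\value{enumi}}
\end{enumerate}

\section{Proofs}

\noindent\textbf{Notation.} Constants $C$ do not depend on $\hbar$, on $t$, or on the parameter $\sigma$ introduced below, and $\hbar$ is always small. Operator norms and inequalities refer to the antisymmetric $N$-particle space. There, $\|F_q(\varphi)\|\le C\|\varphi\|_\infty$. We write $|A|^2=\frac12(A^*A+AA^*)=(\Re A)^2+(\Im A)^2$, and $\{A,B\}=AB+BA$. We write $A\prec B$ if $|\langle\psi,A\psi\rangle|\le\langle\psi,B\psi\rangle$ for all $\psi$. By polarization, this implies
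\begin{equation}\label{polar}
|\langle\psi',A\psi\rangle|\le2\langle\psi',B\psi'\rangle^{1/2}\langle\psi,B\psi\rangle^{1/2}.
\end{equation}

We fix $R_0\ge1$ and a smooth function $\kappa:\RRR^3\to[-1,1]$ which is negative in the interior of $\Omega$ and positive outside $\Omega$. We require $\nabla\kappa\ne0$ on $\partial\Omega$ and $\kappa(v)=1$ for $|v|\ge R_0$. Let $\cD$ be the space of $C^3$ functions supported in $|v|\le R_0+2$. We fix smooth radial functions $\chi\in\cD$ and $\theta$ with values in $[0,1]$, such that $\chi=1$ for $|v|\le R_0+1$, $\theta=1$ for $|v|\le1$, and $\theta=0$ for $|v|\ge2$.

\subsection{Estimates near the Fermi Surface}

Put $c_p=a_p$ for $p\notin\Lambda$ and $c_p=a_p^*$ for $p\in\Lambda$, so that $c_p\psi^0=0$. Normal ordering and contractions always refer to the operators $c_p$. We define
\begin{equation}
\cN=\sum_pc_p^*c_p,\qquad n=\hbar^3\cN,\qquad K=\hbar^3\sum_p|\kappa(\hbar p)|\,c_p^*c_p.
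\end{equation}
Then $K\le n\le C$, and $K$ differs from $F_0(\kappa-1)$ by a constant. For a parameter $\sigma\in[\hbar^{5/4},e^{-1}]$ we set
\[
K_\sigma=K+\sigma^2,\qquad\|\psi\|_\sigma=\|K_\sigma^{1/2}\psi\|,\qquad\ell=\log(1/\sigma),\qquad e_p=|\kappa(\hbar p)|+\sigma.
\]
We often use $\|\psi\|\le\sigma^{-1}\|\psi\|_\sigma$.

If $B$ is a component of $\Omega$, then $\#(\ZZZ^3\cap(y+rB))=|B|r^3+O(r^{3/2})$, uniformly in $y$ \cite{hlawka}. Comparing two dilates of each component gives
\begin{equation}\label{count}
\hbar^3\#\{p:|\kappa(\hbar p)|\le s\}\le Cs\qquad\text{for }\hbar^{3/2}\le s\le\tfrac12.
\end{equation}
In particular, $\#\{p\in\Lambda:p+k\notin\Lambda\}\le C\hbar^{-2}|k|$ for all $k\in\ZZZ^3$.

A \emph{field} is an expression $\sfa(x)=\hbar^{3/2}\sum_pm(p)e^{ip\cdot x}a_p$ with a multiplier $|m|\le1$. It has \emph{radius} $R\ge1$ if $m$ is supported in $|\hbar p|\le R$, and then $\|\sfa(x)\|\le CR^{3/2}$. It is \emph{fast} if $m$ is supported in $|\hbar p|\ge R_0$. We always have $\int\sfa^*\sfa\,dx\le C$, and for fast fields $\int\sfa^*\sfa\,dx\le K$.

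Separating $p\notin\Lambda$ from $p\in\Lambda$ gives $\sfa=\sfc+\sfc'^*$, where $\sfc$ and $\sfc'$ are linear in the $c_p$. We call these a particle field and a hole field. Let $\sfb(x)$ be the product of a particle field and a hole field at $x$. Its Fourier coefficient $\hat\sfb_k$ is a sum of at most $C\hbar^{-2}|k|$ terms $c_pc_{p'}$ on disjoint pairs, with coefficients bounded by $\hbar^3$. Hence
\begin{equation}\label{bb}
\hat\sfb_k\hat\sfb_k^*\le\hat\sfb_k^*\hat\sfb_k+C\hbar^4|k|.
\end{equation}

\begin{lemma}\label{lem:pair}
We have $\hbar^3\sum_pe_pc_p^*c_p=K+\sigma n\le CK_\sigma$ and $n^2\le CK_\sigma$. If each of $\sfc_1,\sfc_2$ is a particle or hole field of radius $R$, then for all $y$,
\begin{equation}\label{pair}
\int\|\sfc_1(x)\sfc_2(x+y)\psi\|^2dx\le CR^3\ell^2\|\psi\|_\sigma^2.
\end{equation}
For $0<|q|\le1/\hbar$ and every bounded function $\phi$,
\begin{equation}\label{onebody}
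\|F_q(\phi)\psi\|\le C\ell\|\phi\|_\infty\|\psi\|_\sigma.
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{count} and $n\le C$, we have $n\le K/s+Cs$ for all $s\ge\sigma$. Choosing $s=\sigma$, and then $s=K_\sigma^{1/2}$ in a joint eigenbasis of $n$ and $K$, gives the first two claims.

For \eqref{pair}, split both fields into shells $s\le e_p<2s$ with $s=\sigma,2\sigma,\ldots$. There are $O(\ell)$ shells. By \eqref{count}, the piece $\sfc_s$ in shell $s$ satisfies
\[
\|\sfc_s(x)\|^2\le CR^3s,\qquad\int\|\sfc_s(x)\psi\|^2dx\le Cs^{-1}\|\psi\|_\sigma^2.
\]
The two fields anticommute, so we may put the piece with the smaller $s$ on the left. The square root of the left-hand side of \eqref{pair} is then at most $CR^{3/2}\|\psi\|_\sigma\sum_{s\le s'}(s/s')^{1/2}$, and the sum is $O(\ell)$.

For \eqref{onebody}, let $\|\phi\|_\infty=1$ and write $F_q(\phi)=\hat\sfb+\hat\sfb'^*+D$, where $D$ conserves $\cN$. The pair operators have radius $C$, and $\|D\psi\|\le\|n\psi\|$. Now use \eqref{pair}, \eqref{bb} and $\hbar^4|q|\le\sigma^2$.
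\end{proof}

A \emph{block} is an operator of the form
\begin{equation}
B=\iint w(x-y)e^{iq\cdot x}\,\sfa_3^*(y)\sfa_1^*(x)\sfa_2(x)\sfa_4(y)\,dx\,dy.
\end{equation}
If $\sfa_1$ and $\sfa_2$ have radii $R_1$ and $R_2$, then by Cauchy-Schwarz,
\begin{equation}\label{crude}
|\langle\psi',B\psi\rangle|\le C\|w\|_1(R_1R_2)^{3/2}\Big(\int\|\sfa_3(y)\psi'\|^2dy\int\|\sfa_4(y)\psi\|^2dy\Big)^{1/2}.
\end{equation}
The normal ordered operator ${:}B{:}$ consists of sixteen terms. We call the terms $\sfc\sfc\sfc\sfc$ and $\sfc^*\sfc^*\sfc^*\sfc^*$ \emph{pure} and the others \emph{mixed}.

\begin{lemma}\label{lem:block}
Suppose that all four fields have radius $R$, that $\|w\|_1\le1$, and that $\hat w$ is supported in $|k|\le2L$, where $L\ge1$. Then
\begin{align}
\text{each mixed term of }{:}B{:}&\ \prec\ CR^3\ell^2\big(1+(\hbar L)^{3/2}\sigma^{-1/2}\big)K_\sigma,\\
\text{each pure term of }{:}B{:}&\ \prec\ CR^3\ell^2\big(1+(\hbar L)^2\sigma^{-1}\big)K_\sigma.
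\end{align}
\end{lemma}

\begin{proof}
For the terms $\sfc^*\sfc^*\sfc\sfc$, fix $x-y$ and apply Cauchy-Schwarz and \eqref{pair}. Up to adjoints, every other term has a pair $\sfb$ at one of the two points $x,y$. It can be written as $\int D(z)\sfb(z)\,dz$, where $D$ is the convolution of $w$ with the two fields at the other point. By \eqref{pair}, it remains to bound $\int\|D(z)^*\psi\|^2dz$.

Suppose first that the two fields in $D$ have the form $\sfc^*\sfc$. The normal ordered part of $\int DD^*dz$ has a kernel of $L^1$ norm at most one, so it is $\prec CR^3\ell^2K_\sigma$ by \eqref{pair}. The contraction is at most $\hbar^3\|w\|_2^2\,n\le C(\hbar L)^3\sigma^{-1}K_\sigma$.

For a pure term, we let $D$ contain the pair $\sfb'$ at $y$. Plancherel's identity, \eqref{bb} and \eqref{pair} give
\[
\int\|D(z)^*\psi\|^2dz\le\sum_{|k|\le2L}\|\hat\sfb_k'^*\psi\|^2\le CR^3\ell^2\|\psi\|^2_\sigma+C(\hbar L)^4\|\psi\|^2.\qedhere
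\]
\end{proof}

\subsection{Commutator Estimates}

Let $D_k\varphi(v)=\hbar^{-1}[\varphi(v+\hbar k/2)-\varphi(v-\hbar k/2)]$. A direct computation gives $\frac i\hbar[H_0,F_q(\varphi)]=F_q(iq\cdot v\,\varphi)$ and
\begin{equation}\label{Q}
Q:=\frac i\hbar[W,F_q(\varphi)]=-i\hbar^6\sum_{k\ne0}\hat V(k)\sum_{p,p'}D_k\varphi\big(\hbar p+\tfrac{\hbar(q+k)}2\big)\,a^*_{p+q+k}a^*_{p'-k}a_{p'}a_p.
\end{equation}
After reordering, the term with a given $k$ equals
\begin{equation}\label{Qk}
-i\hat V(k)\Big(F_{-k}(1)F_{q+k}(D_k\varphi)+O\big(\hbar^3|k|\,\|\varphi\|_{C^1}\big)\Big),
\end{equation}
where the error is measured in operator norm.

For $L=1,2,4,\ldots$ let $\hat V_L(k)=\hat V(k)[\theta(k/L)-\theta(2k/L)]$. By scaling and Poisson summation,
\[
\|V_L\|_1\le CL^{-2},\qquad\|\nabla V_L\|_1\le CL^{-1},\qquad\|V_L\|_\infty\le CL.
\]
Replacing $V$ by $V_L$ defines $W_L$ and $Q_L$. Given $R\ge R_0+2\hbar L$, we define $Q_L^<$ by inserting the factor $\theta(\hbar p'/R)$ in $Q_L$, and we put $Q_L^>=Q_L-Q_L^<$. Let $C_0=4R_0+4$.

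\begin{lemma}\label{lem:dyadic}
Let $|q|\le1/\hbar$, $\varphi\in\cD$ and $\|\varphi\|_{C^3}\le1$. Then
\begin{equation}\label{Qnorm}
\|Q_L\|\le CL^{-1/2},\qquad Q_L^>\prec CR^3L^{-1}K.
\end{equation}
Moreover,
\begin{align}
Q_L&\prec C(\hbar L)^{-1/2}\hbar\sigma^{-1}K_\sigma&&\text{if }\hbar L>C_0,\label{Quv}\\
{:}Q_L^<{:}&\prec C\ell^2\big(L^{-1}+\hbar^2L\sigma^{-1}\big)K_\sigma&&\text{if }\hbar L\le C_0,\ R=R_0+2C_0.\label{Qno}
\end{align}
\end{lemma}

\begin{proof}
Write $\varphi(v)=\int\hat\varphi(\xi)e^{i\xi\cdot v}d\xi$, where $\int(1+|\xi|)|\hat\varphi|\le C$. Then $Q_L=\int\hat\varphi(\xi)B_\xi\,d\xi$, where $B_\xi$ is a block with
\[
\hat w(k)=2\hbar^{-1}\hat V_L(k)\sin(\hbar k\cdot\xi/2),\qquad\|w\|_1\le C|\xi|L^{-1}.
\]
By the support of $\varphi$, we may restrict $\sfa_1$ and $\sfa_2$ to radius $C(1+\hbar L)$ before expanding. In $Q_L^>$, both $\sfa_3$ and $\sfa_4$ may be taken fast. So \eqref{crude} gives the second bound in \eqref{Qnorm}, and the first one for $\hbar L\le C_0$. In $Q_L^<$ all fields may be taken of radius $CR$, and Lemma~\ref{lem:block} gives \eqref{Qno}.

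For $\hbar L>C_0$ we treat the two terms of $D_k\varphi$ separately. Each is a block with $w=V_L/\hbar$, in which $\varphi$ is a multiplier on $\sfa_1$ or on $\sfa_2$. This field has radius $C$, and the other one has radius $C\hbar L$. Since $\hbar|k|>2R_0$, we can split the block into two blocks, in each of which $\sfa_3$ or $\sfa_4$ is fast. Now \eqref{crude} gives $|\langle\psi,Q_L\psi\rangle|\le C\hbar(\hbar L)^{-1/2}\|\psi\|\|K^{1/2}\psi\|$, which implies the remaining claims.
\end{proof}

The first bound in \eqref{Qnorm} holds for every $\varphi\in C_c^3$, with a constant depending on $\varphi$. In particular, $[H,F_q(\varphi)]$ is bounded.

The linearization of \eqref{VP} at $1_\Omega$ acts on test functions $\varphi\in\cD$ by
\begin{equation}
\cA_q\varphi=iq\cdot v\,\varphi+d_q(\varphi)\chi,\qquad d_q(\varphi)=i\hat V(q)\int_\Omega q\cdot\nabla\varphi\,dv.
\end{equation}
Here we have replaced the constant function by $\chi$ in order to stay in $\cD$.

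\begin{lemma}\label{lem:source}
For $0<|q|\le1/\hbar$ and $\varphi\in\cD$,
\begin{equation}
S_q(\varphi):=\frac i\hbar[H,F_q(\varphi)]-F_q(\cA_q\varphi)\ \prec\ C\|\varphi\|_{C^3}\,\ell^2\big(1+\hbar\sigma^{-1}\big)K_\sigma.
\end{equation}
\end{lemma}

\begin{proof}
Let $\|\varphi\|_{C^3}=1$. After summing the bounds of Lemma~\ref{lem:dyadic}, only the contractions of $\sum_{\hbar L\le C_0}Q_L^<$ are left. There is no constant term, since $q\ne0$. The contraction of $a^*_{p'-k}$ with $a_{p'}$ vanishes, since $k\ne0$.

The two exchange contractions give an operator $F_q(\phi)$ with $\|\phi\|_\infty\le C\hbar^3\sum_{0<|k|\le C/\hbar}|k|^{-1}\le C\hbar$. By \eqref{onebody}, it is $\prec C\ell\hbar\sigma^{-1}K_\sigma$.

The direct contraction has $k=-q$. It equals $\tilde d\,F_q(\tilde\chi)$, where $\tilde\chi(v)=\theta((v-\hbar q/2)/R)$ and
\[
\tilde d=i\hat V(q)\,\hbar^3\sum_{p\in\Lambda}D_q\varphi(\hbar p)=d_q(\varphi)+O(\hbar).
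\]
The error $O(\hbar)$ is again covered by \eqref{onebody}. Finally, $F_q(\tilde\chi-\chi)\prec K$, because this operator contains only momenta with $|\hbar p|\ge R_0$.
\end{proof}

The next lemma is the main many-body estimate. It says that, after a small correction, $K$ grows at an appreciable rate only through long waves. It is essential that $\sigma$ may be smaller than $\hbar$.

\begin{lemma}\label{lem:K}
There are $\delta\in(0,1)$ and a bounded self-adjoint operator $G$, independent of $\sigma$, with the following properties. For every $\eta>0$ there are $C,\hbar_0>0$ such that, for $\hbar\le\hbar_0$ and $\hbar^{1+\delta/4}\le\sigma\le e^{-1}$, we have $G\prec\frac12K_\sigma$ and
\begin{equation}\label{Kdot}
\frac i\hbar[H,K+G]\le\eta K_\sigma+C\ell^2\sum_{0<|k|\le C\ell^2}|F_k(k\cdot\nabla\kappa)|^2.
\end{equation}
Moreover, for $q,q'\ne0$,
\begin{equation}\label{double}
\big\|[F_q(\varphi),[F_{q'}(\varphi'),K+G]]\big\|\le C|q'|\hbar^7\|\varphi\|_\infty\|\varphi'\|_\infty.
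\end{equation}
\end{lemma}

\begin{proof}
We use \eqref{Q} with $q=0$ and $\varphi=\kappa-1$, so that $\frac i\hbar[H,K]=\sum_LQ_L$. In this proof, $\hbar^{-O(\delta)}$ stands for $C\hbar^{-a\delta}$ with an absolute number $a$. We take $\delta$ small compared with the inverses of the finitely many numbers $a$ that occur. All terms $o(1)$ are uniform in $\sigma$.

The contractions of $Q_L$ vanish. Indeed, the quadratic part of $W_L$ is diagonal in $p$ and so commutes with $K$, while the commutator of $K$ with a normal ordered quartic operator is again of this kind. The operator $Q_L^>$ has no contractions either, since there $k\ne0$ and $p',p'-k\notin\Lambda$. Thus $Q_L^<={:}Q_L^<{:}$.

\step{Step 1: Momentum transfers away from $1/\hbar$.}
Let $L_0=C_1\ell^2$. By Lemma~\ref{lem:dyadic}, the sum of the $Q_L$ with $L_0<L\le\hbar^{-1+\delta}$ or $L>\hbar^{-1-\delta}$ is
\[
\prec C\big(\ell^2L_0^{-1}+\ell^2\hbar^{1+\delta}\sigma^{-1}+\hbar^{1+\delta/2}\sigma^{-1}\big)K_\sigma\le\big(\tfrac\eta4+o(1)\big)K_\sigma,
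\]
if $C_1$ is large. For $L\le L_0$ we use \eqref{Qk}, \eqref{onebody} and $\|D_k\kappa-k\cdot\nabla\kappa\|_\infty\le C\hbar|k|^2$. Since $\sum_k|k|^{-4}<\infty$, this gives
\[
\Big|\sum_{L\le L_0}\langle\psi,Q_L\psi\rangle\Big|\le C\ell\|\psi\|_\sigma\Big(\sum_{0<|k|\le2L_0}\|F_k(k\cdot\nabla\kappa)\psi\|^2\Big)^{1/2}+o(1)\|\psi\|_\sigma^2.
\]
This is bounded by the right-hand side of \eqref{Kdot} with $\eta/4$ in place of $\eta$.

In the remaining window $\hbar^{-1+\delta}<L\le\hbar^{-1-\delta}$ we take $R=R_0+2\hbar^{-\delta}$. The terms $Q_L^>$ contribute $\hbar^{1-O(\delta)}K$. Let $P$ be the sum of the $Q_L^<$ over the window. For \eqref{Kdot} it remains to find $G$ with
\begin{equation}\label{goal}
\Re P+\frac i\hbar[H,G]\prec o(1)K_\sigma.
\end{equation}

\step{Step 2: Definition of $G$.}
For a function $h$ on $\RRR^9$ let
\[
\mathcal O(h)=\hbar^6\sum_{p_0+p_1=p_2+p_3}h(v_1,v_2,v_3)\,a^*_{p_0}a^*_{p_1}a_{p_2}a_{p_3},\qquad v_i=\hbar p_i.
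\]
With $u=v_2-v_1$ we have $P=\hbar\mathcal O(h_0)$, where
\[
h_0=-ig|u|^{-2}\theta_*(u)\big[\kappa(v_3+u)-\kappa(v_3)\big]\theta(v_2/R).
\]
Here $\theta_*$ is the sum of the dyadic cutoffs of the window. It is supported in $\hbar^\delta/2\le|u|\le2\hbar^{-\delta}$. The change of kinetic energy in $\mathcal O(h)$ is $\Delta=u\cdot(v_3-v_1)$, that is, $[H_0,\mathcal O(h)]=\mathcal O(\Delta h)$. We put $\Theta=\hbar^{-28\delta}$ and
\[
h_1=h_0\int_0^\Theta\Big(1-\frac r\Theta\Big)e^{ir\Delta}dr,\qquad h_2=\frac{h_0}\Theta\int_0^\Theta e^{ir\Delta}dr,\qquad G=\hbar^2\,\Re\mathcal O(h_1).
\]
Since $i\Delta h_1=h_2-h_0$, we get
\begin{equation}\label{homol}
\Re P+\frac i\hbar[H_0,G]=\hbar\,\Re\mathcal O(h_2).
\end{equation}
In every contraction we have $\Delta=0$. Therefore $\mathcal O(h_1)$ and $\mathcal O(h_2)$ are normal ordered, like $\mathcal O(h_0)$.

The functions $h=h_1,h_2$ are smooth and supported in a ball of radius $CR$. Their derivatives up to order $20$ are bounded by $\hbar^{-O(\delta)}$. Fourier expansion gives
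\begin{equation}\label{Orep}
\mathcal O(h)=\int_{\RRR^9}d\xi\,\hat h(\xi)\int dx\;\sfa^*(x)\sfa^*(x+\hbar\xi_1)\sfa(x+\hbar\xi_2)\sfa(x+\hbar\xi_3),
\end{equation}
with $|\hat h(\xi)|\le\hbar^{-O(\delta)}(1+|\xi|)^{-20}$. The multiplier of each field may be the indicator function of any ball of radius at least $CR$. Each inner integral is a block with $\hat w(k)=\theta(k/L)$ and $L=CR/\hbar$.

Lemma~\ref{lem:block} now shows that $G\prec\hbar^{2-O(\delta)}\sigma^{-1}K_\sigma\le\frac12K_\sigma$. It also shows that the mixed terms of $\hbar\mathcal O(h_2)$ are $\prec\hbar^{1-O(\delta)}\sigma^{-1/2}K_\sigma=o(1)K_\sigma$.

We can also verify \eqref{double} here. A commutator with $F_q(\varphi)$ replaces one of the four operators in \eqref{Orep} by another creation or annihilation operator, and multiplies its norm by at most $\hbar^3\|\varphi\|_\infty$. So $G$ contributes $\hbar^{8-O(\delta)}$. For $K$ we use $[F_{q'}(\varphi'),K]=-\hbar^4F_{q'}(\varphi'D_{q'}\kappa)$, and the second commutator gives another factor $\hbar^3$.

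\step{Step 3: The pure terms of $\hbar\mathcal O(h_2)$.}
Up to an adjoint, each pure term has the form
\[
Z=\hbar^7\sum_{i}T_ic_i,\qquad T_i=\sum_{j,k,l}z_{ijkl}\,c_jc_kc_l,
\]
with indices in $\ZZZ^3$. The tensor $z$ is obtained by antisymmetrizing the coefficients of the pure term. By Wick's theorem,
\[
\{T_i,T_i^*\}=6\sum_{j,k,l}|z_{ijkl}|^2-18\sum_{j,k}U_{ijk}^*U_{ijk}+9\sum_jU_{ij}^*U_{ij},
\]
where $U_{ijk}=\sum_lz_{ijkl}c_l$ and $U_{ij}=\sum_{k,l}z_{ijkl}c_kc_l$. Cauchy-Schwarz with the weights $e_i$ and Lemma~\ref{lem:pair} give
\begin{equation}\label{bell}
|\langle\psi,Z\psi\rangle|^2\le C\hbar^{11}\|\psi\|_\sigma^2\Big(\|\psi\|^2\sum_{i,j,k,l}\frac{|z_{ijkl}|^2}{e_i}+\frac1\sigma\sum_{i,j}\|U_{ij}\psi\|^2\Big).
\end{equation}

Consider the first sum. If we fix $u$ and one of the four momenta, then one of $v_1,v_3$ is fixed. The condition $|\Delta|\le\Theta^{-1/2}$ confines the other one to a slab of thickness $4\Theta^{-1/2}\hbar^{-\delta}$, which is larger than $\hbar$. We have $|h_2|^2\le C\hbar^{-2\delta}$ everywhere, and $|h_2|^2\le C\hbar^{-2\delta}\Theta^{-1}$ when $|\Delta|>\Theta^{-1/2}$. Counting lattice points, we find for every $i$ that
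\[
\hbar^6\sum_{j,k,l}|z_{ijkl}|^2\le C\hbar^{-8\delta}\Theta^{-1/2}=C\hbar^{6\delta}.
\]
By \eqref{count}, $\hbar^3\sum_{|\hbar i|\le CR}e_i^{-1}\le CR^3\ell\le C\hbar^{-4\delta}$. So the first sum in \eqref{bell} is at most $C\hbar^{-9+2\delta}$.

For the second sum we use \eqref{Orep} and Minkowski's inequality. For fixed $\xi$ and a fixed permutation of the indices, $\hbar^3U_{ij}$ is a bounded multiple of a Fourier coefficient of a product $\sfc_1(x)\sfc_2(x)$. For fixed $i$, different $j$ give different frequencies. We sum over $j$ by Plancherel's identity and \eqref{pair}, and then over the $O(R^3\hbar^{-3})$ values of $i$. This gives $\sum_{i,j}\|U_{ij}\psi\|^2\le\hbar^{-9-O(\delta)}\|\psi\|_\sigma^2$. Altogether,
\[
Z\prec\big(C\hbar^{1+\delta}\sigma^{-1}+\hbar^{1-O(\delta)}\sigma^{-1/2}\big)K_\sigma=o(1)K_\sigma.
\]

\step{Step 4: The commutator $[W,G]$.}
Let $\mathcal O=\mathcal O(h_1)$. By \eqref{homol} and Steps 2 and 3, the claim \eqref{goal} follows once we show $\hbar[W,\mathcal O]\prec o(1)K_\sigma$.

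Let $U$ be a function on $\TTT^3$ with frequencies $|k|\le2L$, and let $d\Gamma(U)=\sum_iU(x_i)$. The commutator with $d\Gamma(U)$ multiplies the integrand of \eqref{Orep} by
\[
U(x)+U(x+\hbar\xi_1)-U(x+\hbar\xi_2)-U(x+\hbar\xi_3).
\]
In each of the four terms, the radius of one field must be increased by $2\hbar L$. For $\hbar L\le1$ we increase all four radii and use the cancellation. For $\hbar L>1$ we bound the terms separately. This gives
\begin{equation}\label{UO}
\|[d\Gamma(U),\mathcal O]\|\le\hbar^{-O(\delta)}\begin{cases}\hbar\|\nabla U\|_1&\text{if }\hbar L\le1,\\(\hbar L)^{3/2}\|U\|_1&\text{if }\hbar L>1.\end{cases}
\end{equation}
Up to a constant, $W_L=\frac12\hbar^{-3}\sum_k\hat V_L(k)F_k(1)F_{-k}(1)$. By \eqref{onebody}, and \eqref{UO} with $U=e^{ik\cdot x}$,
\[
\sum_{L\le\hbar^{-1/4}}\hbar[W_L,\mathcal O]\prec\hbar^{2-O(\delta)}\sum_{0<|k|\le2\hbar^{-1/4}}|k|^{-1}\sigma^{-1}K_\sigma\le\hbar^{3/2-O(\delta)}\sigma^{-1}K_\sigma=o(1)K_\sigma.
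\]

For $L>\hbar^{-1/4}$ we split $[W_L,\mathcal O]$ into its three-body and two-body parts. The three-body part is $\int\sfa^*(y)[d\Gamma(V_L(\cdot-y)),\mathcal O]\sfa(y)\,dy$, where $\sfa$ has multiplier one. By \eqref{UO}, its norm is at most $\hbar^{1-O(\delta)}L^{-1/2}$.

The two-body part is obtained by multiplying the integrand of \eqref{Orep} by $\hbar^3[V_L(\hbar\xi_1)-V_L(\hbar\xi_2-\hbar\xi_3)]$. In the first term, the radii of the two creation fields increase by $2\hbar L$. In the second term, those of the two annihilation fields do. We bound the outer one of these two fields by $\int\sfa^*\sfa\le C$, and the other three fields by their norms. Since
\[
\hbar^3\int_{\RRR^3}(1+|\xi|)^{-4}|V_L(\hbar\xi)|\,d\xi\le C\min(\hbar^3L,L^{-2}),
\]
the two-body part has norm at most $\hbar^{-O(\delta)}\min(\hbar^3L,L^{-2})(1+\hbar L)^{3/2}$. Summing over $L$, we find
\[
\sum_{L>\hbar^{-1/4}}\hbar\|[W_L,\mathcal O]\|\le\hbar^{17/8-O(\delta)}+\hbar^{3-O(\delta)}=o(\sigma^2).
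\]
This proves \eqref{goal}.
\end{proof}

\subsection{Propagation Estimates}

We begin with the linearized dynamics. The identity $d_q((z-iq\cdot v)^{-1})=1-\varepsilon_q(z)$ shows that $\cA_{q_j}(\chi\varphi_j)=z_j\chi\varphi_j$. Taking differences and derivatives in $z$, it also gives
\begin{equation}\label{orth}
d_q(\varphi_i\varphi_j)=\delta_{ij}\,\varepsilon_q'(z_j)\qquad\text{if }q_i=q_j=q.
\end{equation}

\begin{lemma}\label{lem:linear}
There is $\lambda_1\in(0,\lambda)$ with the following property. For every $q\ne0$ and $\phi\in\cD$, one can subtract from $\phi$ a linear combination of the $\chi\varphi_j$ with $q_j=q$ such that the remainder $\phi^\perp$ satisfies
\[
\|e^{s\cA_q}\phi^\perp\|_{C^3}\le C|q|^Ce^{\lambda_1s}\|\phi\|_{C^3},\qquad s\ge0.
\]
\end{lemma}

\begin{proof}
Choose $\lambda_0\in(0,\lambda)$ such that the $(q_j,z_j)$ are the only zeros with $\Re z\ge\lambda_0$. Let $u(s)=e^{s\cA_q}\phi^\perp$ and $d(s)=d_q(u(s))$. Then
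\begin{equation}\label{duhamel}
u(s)=e^{isq\cdot v}\phi^\perp+\chi\int_0^se^{i(s-s')q\cdot v}d(s')\,ds'.
\end{equation}
So the Laplace transform of $d$ is $\varepsilon_q(z)^{-1}d_q(\phi^\perp/(z-iq\cdot v))$. By \eqref{orth} and (U), we can choose the linear combination so that the second factor vanishes at all $z_j$ with $q_j=q$. Recall that $|\varepsilon_q|\ge1/2$ on $\Re z\ge\lambda_0$ for all but finitely many $q$. Hence the Laplace transform lies in the Hardy space of this half-plane, with norm at most $C|q|^C\|\phi\|_{C^3}$. By the Paley-Wiener theorem, $\|e^{-\lambda_0s}d\|_2$ obeys the same bound. Inserting this in \eqref{duhamel} proves the claim for any $\lambda_1\in(\lambda_0,\lambda)$.
\end{proof}

Fix $\lambda_2\in(\lambda_1,\lambda)$, and put $\beta=\delta/8$ and $\beta'=\min(\beta/8,1-\lambda_2/\lambda)$. The expected amplitude of the instability is $\alpha$, and from now on we let $\sigma$ depend on it:
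\[
\alpha=\hbar^2e^{\lambda t},\qquad\sigma=\alpha^{1/2+\beta}.
\]
We consider times $t\ge0$ with $\alpha\le\alpha_0$, where $\alpha_0$ is a small constant. Then $\sigma\ge\hbar^{1+\delta/4}$ and $\hbar/\sigma\le\alpha^{-\beta}$. We define
\begin{align}
Z_j&=\hbar^{-2}e^{-z_jt}F_{q_j}(\chi\varphi_j),\qquad\qquad\cK=\alpha^{-1-3\beta/2}(K_\sigma+G),\nonumber\\
Y^\perp&=\alpha^{-2}\sum_{0<|q|\le1/\hbar}|q|^{-M}\sum_{\phi\in\{\chi,\,q\cdot\nabla\kappa\}}\int_0^\infty e^{-2\lambda_2s}\big|F_q(e^{s\cA_q}\phi^\perp)\big|^2ds,\label{Yperp}\\
X&=\sum_j|Z_j|^2+Y^\perp+\cK.\nonumber
\end{align}
By Lemma~\ref{lem:linear} we can fix $M$ so large that
\begin{equation}\label{M}
\sum_{q,\phi}|q|^{1-M}\int_0^\infty e^{-2\lambda_2s}\|e^{s\cA_q}\phi^\perp\|_{C^3}^2\,ds<\infty.
\end{equation}
All these operators are bounded and have bounded commutators with $H$. We write $\dot A=\partial_tA+\frac i\hbar[H,A]$ and $\langle A\rangle_t=\langle\psi^t,A(t)\psi^t\rangle$.

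\begin{lemma}\label{lem:lyap}
Let $b\in\mathbb C^J$ be admissible, $y\in\RRR$ and $\epsilon\in(0,1]$. Put $Z_b=\sum_jb_jZ_j$, which is self-adjoint, and $X'=(Z_b-y)^2+\epsilon X$. Then for $\alpha(t)\le\alpha_0$ and every number $r\ge1$,
\begin{equation}\label{resolvent}
\big\langle(r+X')^{-1}\big\rangle_t\ge\big\langle(r+X')^{-1}\big\rangle_0-C_{b,\epsilon}\,\alpha(t)^{\beta/4}.
\end{equation}
\end{lemma}

\begin{proof}
We prove the operator inequality
\begin{equation}\label{Xdot}
\dot X'\le C_{b,\epsilon}\,\alpha^{\beta/4}(1+X'^2).
\end{equation}
The derivative of $(r+X')^{-1}$ is $-(r+X')^{-1}\dot X'(r+X')^{-1}$, and $1+X'^2\le(r+X')^2$. So \eqref{resolvent} follows from \eqref{Xdot} by integration in time.

\step{Control of $\cK$.}
Let $\Pi=\alpha^{-2}\sum_{q,\phi}|q|^{-M}|F_q(\phi^\perp)|^2$, with the same sums as in \eqref{Yperp}. We use Lemma~\ref{lem:K} with $\eta=\lambda/2$. The derivative of the prefactor of $\cK$ absorbs the term $\eta K_\sigma$. The derivative of $\sigma^2$ contributes $C\alpha^{\beta/2}$. Decomposing $k\cdot\nabla\kappa$ as in Lemma~\ref{lem:linear}, we find
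\begin{equation}\label{cKdot}
\dot\cK\le C\alpha^{\beta/2}+C\ell^C\alpha^{1-3\beta/2}\Big(\sum_j|Z_j|^2+\Pi\Big)\le C\alpha^{\beta/2}(1+X)+\Pi,
\end{equation}
if $\alpha_0$ is small.

\step{Control of the squares.}
Let $Y=X'-\epsilon\cK$. We can write $Y=\int x_\iota^2\,\mu(d\iota)$. One of the $x_\iota$ is $Z_b-y$. The others are real or imaginary parts of operators $\alpha^{-1}F_{q_\iota}(\phi_\iota)$ with $\|\phi_\iota\|_{C^3}=1$. By \eqref{M}, the measure $\mu$ has bounded mass, also when weighted with $|q_\iota|$.

The linear part of the dynamics leaves each $Z_j$ constant. In $Y^\perp$ it acts as $\partial_s$ on the square. Integrating by parts in $s$, we get
\begin{equation}\label{Ydot}
\dot Y=-2\epsilon(\lambda-\lambda_2)Y^\perp-\epsilon\Pi+\int\{x_\iota,s_\iota\}\,\mu(d\iota).
\end{equation}
Here $s_\iota$ is built from the operators $S_q$ in the same way as $x_\iota$ is built from the $F_q$. By Lemma~\ref{lem:source},
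\[
s_\iota\prec C\ell^2\alpha^{-1-\beta}K_\sigma\le C\alpha^{\beta/4}\cK.
\]
Hence $\{x_\iota,s_\iota\}\le C\alpha^{\beta/4}(x_\iota\cK x_\iota+\cK)$ by \eqref{polar}. Next,
\[
2\int x_\iota\cK x_\iota\,\mu(d\iota)=\{Y,\cK\}-\int[x_\iota,[x_\iota,\cK]]\,\mu(d\iota).
\]
We have $2\epsilon\{Y,\cK\}=X'^2-(Y-\epsilon\cK)^2\le X'^2$. By \eqref{double}, the last integral has norm at most $C\hbar^7\alpha^{-3-3\beta/2}\le C$. Adding $\epsilon$ times \eqref{cKdot} to \eqref{Ydot} now gives \eqref{Xdot}.
\end{proof}

\begin{lemma}\label{lem:initial}
At $t=0$, the moments of $Z_b$ in the state $\psi^0$ converge to those of a centered Gaussian variable with variance
\begin{equation}\label{variance}
\frac12\sum_q\int_{\partial\Omega}|q\cdot\mathbf n|\,\Big|\sum_{j:\,q_j=q}b_j\varphi_j\Big|^2dS.
\end{equation}
For every real polynomial $u$, we have $\langle u(Z_b)Xu(Z_b)\rangle_0\le C_{u,b}$.
\end{lemma}

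\begin{proof}
The pair creation and annihilation parts of $\hbar^{-2}F_q(\phi)$ have kernels of Hilbert-Schmidt norm at most $C|q|^{1/2}\|\phi\|_\infty$. The remaining part is bounded by $\hbar\|\phi\|_\infty\cN$. Hence
\[
\|\hbar^{-2}F_q(\phi)\psi\|\le C|q|^{1/2}\|\phi\|_\infty\|(\cN+1)\psi\|.
\]
By \eqref{M} and $K\le\hbar^3\cN$, it follows that $X\le C(\cN+1)^2$ at $t=0$. The vector $u(Z_b)\psi^0$ has bounded norm and a bounded number of excitations. This proves the second claim.

Write $Z_b=B+B^*+D$, where $B$ annihilates a pair and $D$ conserves $\cN$. The coefficients of $B$ are $O(\hbar)$, and each momentum occurs in at most $J$ of its terms. On vectors with a bounded number of excitations we therefore have $D=O(\hbar)$ and $[B,B^*]=\|B^*\psi^0\|^2+O(\hbar^2)$. Since $B\psi^0=0$, the moments are asymptotically Gaussian with variance
\[
\|B^*\psi^0\|^2=\sum_q\hbar^2\sum_{p\in\Lambda,\ p+q\notin\Lambda}\big|\phi_q(\hbar p+\hbar q/2)\big|^2,\qquad\phi_q=\sum_{j:\,q_j=q}b_j\varphi_j.
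\]
Each progression $\hbar(p+\ZZZ q)$ that meets a given component of $\Omega$ has exactly one last point in it. Projected to $q^\perp$, the progressions form a lattice with $|q|\hbar^{-2}$ points per unit area, counted with multiplicity. So the inner sum, multiplied by $\hbar^2$, is a Riemann sum with limit $\int_{\partial\Omega}(q\cdot\mathbf n)_+|\phi_q|^2dS$. Since $\phi_{-q}=\overline{\phi_q}$, this gives \eqref{variance}.
\end{proof}

Now take $b=0$, $y=0$, $\epsilon=1$ and $r=\alpha(t)^{-\beta'}$ in \eqref{resolvent}. Since $\langle X\rangle_0\le C$, we obtain
\[
\big\langle X(r+X)^{-1}\big\rangle_t\le Cr^{-1}+Cr\alpha^{\beta/4}\le C\alpha^{\beta'}.
\]
The function $x/(r+x)$ is operator monotone. Therefore
\begin{equation}\label{tight}
\Big\langle\frac{A}{\alpha^{-\beta'}+A}\Big\rangle_t\le C\alpha^{\beta'}\qquad\text{whenever }0\le A\le X.
\end{equation}
We will apply this to $A=\frac12\alpha^{-1-3\beta/2}K$ and to $A=Y^\perp$.

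\subsection{Solutions of the Vlasov-Poisson Equation}

For $0\le f\le1$ with mass $|\Omega|$, the Hardy-Littlewood-Sobolev inequality and interpolation give
\begin{equation}\label{HLS}
\int\rho_f|E_f|\le C\|\rho_f\|_{3/2}^2\le C\int\rho_f^{5/3}\le C\iint|v|^2f.
\end{equation}
So the vector field $(v,E_f)$ is integrable with respect to a weak solution $f$, locally in time. We use two known results.

The first is the \emph{superposition principle}. Suppose that a weakly continuous curve of probability measures on $\RRR^d$ or $\RRR^{\mathbb N}$ solves a continuity equation with a Borel vector field whose components are integrable. Then the curve is the family of time marginals of a probability measure on integral curves. See \cite[Theorem~8.2.1]{AGS} and \cite[Theorem~7.1]{AT}.

The second is \emph{global existence}. For bounded, compactly supported initial data on $\TTT^3\times\RRR^3$, equation \eqref{VP} has a global weak solution whose velocity support is bounded on bounded time intervals. This follows by approximation from the a priori bounds in \cite{BR,pallard}.

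The next lemma is a variant of the coupling arguments of \cite{dobrushin,loeper} in which only one of the two solutions needs a bounded density.

\begin{lemma}\label{lem:unique}
Let $f$ and $\bar f$ be weak solutions that agree at one time. If the velocity support of $\bar f$ is bounded on bounded time intervals, then $f=\bar f$.
\end{lemma}

\begin{proof}
By time reversal it is enough to argue forward from time $0$. Represent $f$ by a measure $\pi$ on trajectories $z(\cdot)=(x(\cdot),v(\cdot))$. The field $E_{\bar f}$ is log-Lipschitz, so $\bar f$ is transported by its flow. Let $\bar z(\cdot)$ be the trajectory of this flow that starts at $z(0)$. Put
\[
d(\tau)=\min\Big(1,\sup_{s\le\tau}|z(s)-\bar z(s)|\Big),\qquad D(\tau)=\int d(\tau)\,d\pi.
\]
Only trajectories with $d<1$ contribute to $\partial_\tau D$. Their velocities are bounded and $f\le1$, so their spatial density is bounded. By Jensen's inequality,
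\[
\partial_\tau D\le CD\log(C/D)+C\|E_f-E_{\bar f}\|_1.
\]
For $|y|\le1$ we have $\|\nabla V(\cdot+y)-\nabla V\|_1\le C|y|\log(e/|y|)$. Hence the last term is also at most $CD\log(C/D)$, and Osgood's lemma gives $D=0$.
\end{proof}

From now on $\alpha=e^{\lambda\tau}$. This agrees with the earlier definition when $t=T+\tau$.

\begin{lemma}\label{lem:exist}
For each admissible $\zeta$ there is a weak solution $f^\zeta$ on $\RRR$ that satisfies \eqref{asympt} and has bounded velocity support on bounded time intervals. For $\tau\le\tau_0(\zeta)$ it has the form $1_\Omega\circ\cV$, where $\cV$ is $C^1$, is constant along characteristics, and satisfies $\|\cV(\tau)-v\|_{C^1_{x,v}}\le C_\zeta\alpha$.
\end{lemma}

\begin{proof}
Constants in this proof may depend on $\zeta$. Let $\rho(\tau,x)$ be continuous and of mean zero, with $\|\rho(\tau)\|_{C^{1/2}}\le C\alpha$ for $\tau\le\tau_0$. Then $E=-\nabla V*\rho$ satisfies $\|E(\tau)\|_{C^1}\le C\alpha$. Let $x(s)$ be the characteristic of $E$ that passes through $(x,v)$ at time $\tau$, and define
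\[
\cV(\tau,x,v)=v-\int_{-\infty}^\tau E(s,x(s))\,ds,\qquad\mathsf e(\tau,x,v)=\int_0^\infty E(\tau-s,x-sv)\,ds.
\]
If $\tau_0$ is sufficiently negative, then $|\nabla_{x,v}x(s)|\le C(1+\tau-s)$ and $|x(s)-x+(\tau-s)v|\le C\alpha(\tau-s)$. Therefore $\|\cV-v\|_{C^1}\le C\alpha$ and $\cV=v-\mathsf e+O(\alpha^2)$.

It follows that the boundary of $\{v:\cV(\tau,x,v)\in\Omega\}$ is a normal graph over $\partial\Omega$. Its height is $\mathsf e\cdot\mathbf n+O(\alpha^2)$, and it is Lipschitz in $(\tau,x)$ with constant $C\alpha$. The function $f=1_\Omega\circ\cV$ solves the linear Vlasov equation with field $E$, and so has mass $|\Omega|$. By the divergence theorem and $\nabla\cdot E=g\rho$,
\[
\rho_f-|\Omega|=\cL\rho+\cR(\rho),\qquad\cL\rho=\int_{\partial\Omega}\mathsf e\cdot\mathbf n\,dS=-g\int_0^\infty s\int_\Omega\rho(\tau-s,x-sv)\,dv\,ds.
\]
The remainder $\cR(\rho)$ has mean zero, is bounded by $C\alpha^2$, and has Lipschitz constant $C\alpha$. Thus $\|\cR(\rho)(\tau)\|_{C^{1/2}}\le C\alpha^{3/2}$.

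We have $\cL e^{z\tau-iq\cdot x}=(1-\varepsilon_q(z))e^{z\tau-iq\cdot x}$. On functions of mean zero, $\cL$ is a convolution with an element of the Banach algebra $L^1(\RRR_+\times\TTT^3,e^{-5\lambda s/4}ds\,dx)$. Since $\varepsilon_q(z)\ne0$ for $\Re z\ge5\lambda/4$, Wiener's lemma shows that the same is true of $(1-\cL)^{-1}-1$. The real function
\[
\rho^\zeta=\sum_j\zeta_j\,\varepsilon_{q_j}'(z_j)^{-1}e^{z_j\tau-iq_j\cdot x}
\]
satisfies $\cL\rho^\zeta=\rho^\zeta$. Consider the map $\tilde\rho\mapsto(1-\cL)^{-1}\cR(\rho^\zeta+\tilde\rho)$ on the closed convex set of continuous functions of mean zero with $\|\tilde\rho(\tau)\|_{C^{1/2}}\le\alpha^{5/4}$. It maps this set into itself if $\tau_0$ is sufficiently negative. It is continuous for locally uniform convergence, and its range is equicontinuous. By the Schauder-Tychonoff theorem it has a fixed point.

For $\rho=\rho^\zeta+\tilde\rho$, the function $f$ solves \eqref{VP}, and $\|f-1_\Omega\|_1\le C\alpha$. Moreover,
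\[
f(\tau)_{q_j}(\varphi_j)=\sum_{i:\,q_i=q_j}\frac{\zeta_ie^{z_i\tau}}{\varepsilon'_{q_i}(z_i)}\,d_{q_j}(\varphi_i\varphi_j)+O(\alpha^{5/4}),
\]
so \eqref{asympt} follows from \eqref{orth}. Global existence extends $f$ beyond $\tau_0$.
\end{proof}

For a classical distribution $f$ we put $K(f)=\iint|\kappa||f-1_\Omega|=f_0(\kappa)-\int_\Omega\kappa$. We define $Y^\perp(f)$ by \eqref{Yperp}, with $f_q$ in place of $F_q$ and with the sum over all $q\ne0$.

\begin{lemma}\label{lem:rigid}
Let $f$ be a weak solution on $\RRR$. Suppose that, for all sufficiently negative integers $\tau$,
\begin{equation}\label{decay}
K(f(\tau))\le C\alpha^{1+\beta},\qquad Y^\perp(f(\tau))\le C\alpha^{-\beta'}.
\end{equation}
Then the limits $\zeta_j=\lim_{\tau\to-\infty}e^{-z_j\tau}f(\tau)_{q_j}(\chi\varphi_j)$ exist, and $f$ is the solution $f^\zeta$ of Lemma~\ref{lem:exist}.
\end{lemma}

\begin{proof}
\textbf{Step 1: Relative estimates.}
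Let $\bar f=1_\Omega\circ\cV$ be either $1_\Omega$ or one of the solutions of Lemma~\ref{lem:exist}, and let $\tau$ be sufficiently negative. Put
\[
h=f-\bar f,\qquad\bar\kappa=\kappa\circ\cV,\qquad\bar K=\iint\bar\kappa h=\iint|\bar\kappa||h|,\qquad m(x)=\int_{|v|\le R_0+2}|h|\,dv.
\]
For all $s>0$ we have $m\le Cs+s^{-1}\int|\bar\kappa||h|\,dv$. Hence $\|m\|_2^2\le C\bar K$. Also, $m\le C$ and $\|(1-\chi)h\|_1\le\bar K$.

We split $E_h=E_{\chi h}+E_{(1-\chi)h}$. For every $L\ge1$,
\begin{align*}
\|E_{\chi h}\|_2&\le CL^{-1}\|m\|_2+C\sum_{0<|q|<L}|h_q(\chi)|,\\
\int|E_{(1-\chi)h}|\,m&\le\bar K\|\nabla V\|_{4/3}\|m\|_4\le C\bar K^{5/4}.
\end{align*}
The function $\bar\kappa$ is transported by the flow of $\bar f$, and $\int\bar f\nabla_v\bar\kappa\,dv=0$. Therefore $\partial_\tau\bar K=\iint h\,E_h\cdot\nabla_v\bar\kappa$. It follows that $|\partial_\tau\bar K|\le C\bar K$ and, for every $\eta>0$,
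\begin{equation}\label{classK}
\partial_\tau\bar K\le\eta\bar K+C\bar K^{5/4}+C_\eta\sum_{0<|q|\le C_\eta}|h_q(\chi)|^2.
\end{equation}
Next we write $E_ff-E_{\bar f}\bar f=E_h1_\Omega+E_h(\bar f-1_\Omega)+E_{\bar f}h+E_hh$. We have $\|E_{\bar f}\|_\infty\le C\alpha$ and $\sup_x\int|\bar f-1_\Omega|\,dv\le C\alpha$. The first term contributes $d_q(\phi)h_q(1)$ to $\partial_\tau h_q(\phi)$. So, for $q\ne0$ and $\phi\in\cD$,
\begin{equation}\label{classS}
\big|\partial_\tau h_q(\phi)-h_q(\cA_q\phi)\big|\le C\|\phi\|_{C^1}\big(\bar K+\alpha\bar K^{1/2}\big).
\end{equation}

\step{Step 2: Existence of $\zeta$.}
Take $\bar f=1_\Omega$. By Gronwall's inequality, the first bound in \eqref{decay} holds for all sufficiently negative real $\tau$. By \eqref{classS}, the derivative of $e^{-z_j\tau}f_{q_j}(\chi\varphi_j)$ is $O(\alpha^\beta)$. So the limits $\zeta_j$ exist, and $\zeta$ is admissible.

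\step{Step 3: Gronwall estimate.}
Now take $\bar f=f^\zeta$. Since $|\bar\kappa-\kappa|\le C\alpha$ and $\|f-1_\Omega\|_1\le CK(f)^{1/2}$, we have $\bar K\le C(K(f)+\alpha^2)\le C\alpha^{1+\beta}$. Define
\[
\bar X=\alpha^{-2}\sum_j|h_{q_j}(\chi\varphi_j)|^2+\alpha^{2\beta'}Y^\perp(h)+\alpha^{-1-\beta/2}\bar K.
\]
Since $Y^\perp(\bar f)\le C$, the assumption \eqref{decay} and the choice of $\zeta$ show that $\bar X\to0$ along the negative integers.

We differentiate $\bar X$ as in \eqref{Ydot}. The derivative of the factor $\alpha^{2\beta'}$ is absorbed because $\beta'\lambda\le\lambda-\lambda_2$. In \eqref{classK} with $\eta=\lambda/2$, the first two terms are absorbed by the derivative of $\alpha^{-1-\beta/2}$. The last term is treated as in \eqref{cKdot}, using $\alpha^{1-\beta/2}\ll\alpha^{2\beta'}$. Finally, the right-hand side of \eqref{classS}, divided by $\alpha$, is at most $C\|\phi\|_{C^1}\alpha^{3\beta/4}\bar X^{1/2}$. Together these give
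\[
\partial_\tau\bar X\le C\alpha^{3\beta/4}\bar X.
\]
The coefficient is integrable at $-\infty$. Hence $\bar X=0$, and so $f=f^\zeta$, for sufficiently negative $\tau$. Lemma~\ref{lem:unique} extends this to all $\tau$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop}]
Existence is Lemma~\ref{lem:exist}. Suppose that $f$ satisfies \eqref{asympt}. Then $Y^\perp(f)\le C$. With $\bar f=1_\Omega$ in Step~1 above, we have $|\partial_\tau K(f)|\le C\|h\|_1\|m\|_4\le C\alpha^{5/4}$, and hence $K(f)\le C\alpha^{5/4}$. So \eqref{decay} holds, and inserting $\chi$ does not change the limits in \eqref{asympt}. Lemma~\ref{lem:rigid} gives uniqueness. Injectivity follows from Lemma~\ref{lem:unique}.
\end{proof}

The map $\zeta\mapsto f^\zeta$ is Borel measurable, since it is the inverse of an injective Borel map on the Borel set of weak solutions that satisfy \eqref{asympt} for some $\zeta$.

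\subsection{Proof of Main Theorems}

We first show that every limit point of the many-body dynamics is a random weak solution.

\begin{lemma}\label{lem:limit}
Every sequence $\hbar\to0$ has a subsequence for which there is a random weak solution $f$ on $\RRR$ such that, for all $\tau$ and all test functions as in Theorem~\ref{thm:2},
\begin{equation}\label{moments}
\big\langle F_{k_1}(\phi_1)\cdots F_{k_m}(\phi_m)\big\rangle_{T+\tau}\to\EEE\prod_if(\tau)_{k_i}(\phi_i).
\end{equation}
\end{lemma}

\begin{proof}
For fixed $x_j$, apply the Lieb-Thirring inequality in the other variables with the potential $V(\cdot-x_j)\in L^{5/2}$. Summing over $j$ gives $\pm W\le\frac12H_0+CN$. By conservation of energy,
\begin{equation}\label{energy}
\langle F_0(|v|^2)\rangle_t\le C\qquad\text{for all }t.
\end{equation}

Fix a countable dense family of test functions. By \eqref{Qnorm}, the left-hand sides of \eqref{moments} are bounded and Lipschitz in $\tau$, uniformly in $\hbar$. So they converge locally uniformly along a subsequence. The commutators of the $F_k(\phi)$ are $O(\hbar^3)$ in norm. Therefore the limits are the moments of a weakly continuous family of probability measures $\nu_\tau$ on a product of compact intervals.

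Let $s(x,v)$ be a finite sum of functions $e^{ik\cdot x}\phi(v)$, with Weyl quantization $\mathrm{Op}(s)$. Then $\mathrm{Op}(|s|^2)=\mathrm{Op}(s)^*\mathrm{Op}(s)+O(\hbar)$ in norm. For fermions, $0\le d\Gamma(A)\le\tr A$ whenever $A\ge0$. So the observable with symbol $|s|^2$ lies between $-o(1)$ and $\iint|s|^2+o(1)$. Consequently $\nu_\tau$ is concentrated on functions $0\le f\le1$. By \eqref{energy}, these have mass $|\Omega|$, and $\int\nu_\tau(df)\iint|v|^2f\le C$.

We now pass to the limit in the time derivative of \eqref{moments}. By \eqref{Qnorm}, the dyadic pieces of $V$ beyond $L$ contribute $O(L^{-1/2})$, uniformly in $\hbar$. For the finitely many remaining $k$ we use \eqref{Qk}. By \eqref{energy}, replacing $F_{-k}(1)$ by $F_{-k}(\theta(\cdot/R))$ costs $O(R^{-1})+O(\hbar^3)$. The same truncations are allowed in the classical expressions. Letting $\hbar\to0$, then $R\to\infty$, and then $L\to\infty$, we find that $\nu_\tau$ solves the continuity equation in which the coordinate $f_q(\phi)$ has velocity
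\[
f_q(iq\cdot v\,\phi)+\iint f\,e^{iq\cdot x}E_f\cdot\nabla\phi.
\]
This holds first against polynomials, and then by approximation against smooth cylinder functions. Each velocity is bounded, since $f\le1$ and $\|E_f\|_1\le C$.

We apply the superposition principle on unit time intervals and glue the resulting measures. This gives a random distributional solution of \eqref{VP} with marginals $\nu_\tau$. By Fubini's theorem, almost surely its kinetic energy is locally integrable and its mass is $|\Omega|$ for almost all $\tau$. By \eqref{HLS} the mass is constant, so it is a weak solution.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:2}]
Let $f$ be any limit point from Lemma~\ref{lem:limit}. It suffices to show that $f$ has the law of $f^\zeta$.

\step{The limit lies on the unstable manifold.}
At a fixed $\tau$, the operator $K$ and the terms of $Y^\perp$ are uniformly bounded polynomials in the $F_q(\phi)$. The sum and the integral in \eqref{Yperp} converge in norm, uniformly in $\hbar$. By polynomial approximation, \eqref{tight} therefore passes to the limit. Markov's inequality gives, for $\alpha\le\alpha_0$,
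\[
\mathbb P\big(K(f(\tau))>\alpha^{1+\beta}\big)+\mathbb P\big(Y^\perp(f(\tau))>\alpha^{-\beta'}\big)\le C\alpha^{\beta'}.
\]
The right-hand side is summable over the negative integers. By the Borel-Cantelli lemma, \eqref{decay} holds almost surely. By Lemma~\ref{lem:rigid}, $f=f^\zeta$ for a random admissible vector $\zeta$.

\step{The law of $\zeta$.}
Fix an admissible $b$, and put $\zeta_b=\sum_jb_j\overline{\omega_j}\zeta_j$ and $P(x)=(1+x^2)^{-1}$. Let $\mathcal G$ be a centered Gaussian variable with variance \eqref{variance}. We apply \eqref{resolvent} with $r=1$.

At time $T+\tau$ we use $(1+X')^{-1}\le P(Z_b-y)$. At time $0$ we use, for any real polynomial $u$,
\[
\big\langle(1+X')^{-1}\big\rangle_0\ge2\big\langle u(Z_b)\big\rangle_0-\big\langle u(Z_b)(1+X')u(Z_b)\big\rangle_0.
\]
Note that $Z_j=e^{-iT\Im z_j}e^{-z_j\tau}F_{q_j}(\chi\varphi_j)$ at time $T+\tau$. We let $\hbar\to0$, then $\tau\to-\infty$, and then $\epsilon\to0$. With Lemma~\ref{lem:initial} we obtain
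\[
\EEE\,P(\zeta_b-y)\ge\EEE\Big[2u(\mathcal G)-u(\mathcal G)^2\big(1+(\mathcal G-y)^2\big)\Big].
\]
Polynomials are dense in the $L^2$ space of the Gaussian measure weighted with $1+(x-y)^2$. So the supremum of the right-hand side over $u$ is $\EEE\,P(\mathcal G-y)$. Hence
\[
\EEE\,P(\zeta_b-y)\ge\EEE\,P(\mathcal G-y)\qquad\text{for all }y\in\RRR.
\]
Both sides are continuous in $y$ and have integral $\pi$, so they are equal. The Fourier transform of $P$ has no zeros, and thus $\zeta_b$ and $\mathcal G$ have the same law. Since $b$ is arbitrary, $\zeta$ is Gaussian with covariance \eqref{cov}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:1}]
For \eqref{upper} we may assume $\alpha\le\alpha_0$, since the left-hand side is at most $2$. The state $\psi^t$ is an eigenvector of the total momentum, so $\gamma_{\psi^t}$ is diagonal in $p$. Therefore the left-hand side equals $N^{-1}\langle\cN\rangle_t$. By Lemma~\ref{lem:pair}, this is at most $C\langle K_\sigma\rangle_t^{1/2}$. Since $K\le C$, the bound \eqref{tight} gives $\langle K\rangle_t\le\alpha^{1+\beta}+C\alpha^{\beta'}$. This proves \eqref{upper} with $c=\beta'/2$.

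Suppose that \eqref{lower} fails. Then, along a sequence $\hbar\to0$, there are Slater determinants whose excitation number operators $\cN'$ satisfy $\langle\cN'\rangle_{T+\tau}=o(N)$. We may assume that the limits $\omega_j$ exist. Decompose $F=F_k(\phi)$ with respect to such a determinant into a constant $F^{(0)}$, two pair operators, and a part that conserves $\cN'$. The kernels of the pair operators have Hilbert-Schmidt norm $O(\hbar^3N^{1/2})$, and $\cN'\le2N$. Hence
\[
\big\|(F-F^{(0)})\psi^{T+\tau}\big\|\le C\hbar^3N^{1/2}\langle\cN'+1\rangle_{T+\tau}^{1/2}\to0.
\]
By Theorem~\ref{thm:2}, $f^\zeta(\tau)$ is then deterministic, and by Proposition~\ref{prop} so is $\zeta$. This contradicts \eqref{cov}, which gives each $\zeta_j$ a positive variance.
\end{proof}

\end{document}
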